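\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\e{\varepsilon}
\def\les{\lesssim}
\def\E{\mathcal{E}}
\def\F{\mathcal{F}}
\def\va{\mathbf{a}}
\def\vb{\mathbf{b}}
\def\vc{\mathbf{c}}
\def\vd{\mathbf{d}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}

\begin{document}

\title[Lifespan for quadratic derivative Schr\"odinger equations]{Quadratic Derivative Schr\"odinger Equations in the Plane: Almost Global Existence and Blow-up of Small Solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study small, smooth and localized solutions of the Schr\"odinger equation in $2+1$ dimensions with a polynomial nonlinearity whose quadratic terms contain derivatives. We show that global existence fails in this class: there are explicit equations all of whose nonzero solutions blow up in finite time. On the other hand, for every equation in the class, data of size $\e$ give a solution which keeps size $\e$ up to time $\exp(c\e^{-2})$. For generic equations this time scale is optimal.
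\end{abstract}

\maketitle

\section{Introduction}

We consider the initial value problem
\begin{equation}\label{eq}
\begin{cases}
iu_t+\Delta u=P(u,\bar u,\nabla u,\nabla\bar u), & t\ge 0,\ x\in\R^2,\\
u(0,x)=u_0(x),
\end{cases}
\end{equation}
under the following standing assumption:

\medskip
\noindent (H) \emph{$P$ is a polynomial without constant or linear terms, and each of its quadratic monomials contains at least one derivative.}
\medskip

The local theory has to recover a derivative, and it needs some decay of the data. The reason is Mizohata's condition \cite{Mi}: the $L^2$ theory of an equation with a first order term requires bounds on the integrals of its coefficient along lines. Bejenaru \cite{Be1,Be2} built this condition into his function spaces and solved the planar quadratic problem on bounded time intervals at low regularity. (His equation $iu_t-\Delta u=P$ is the conjugate of ours.) Large data were then treated by Bejenaru and Tataru \cite{BT}. We only use the smooth theory of Kenig, Ponce and Vega \cite{KPV1,KPV2}, with persistence of regularity and decay. Put $\|f\|_{\Sigma^j}=\sum_{|\alpha|+|\beta|\le j}\|x^\alpha\partial^\beta f\|_{L^2}$.

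\begin{theorem}[\cite{KPV1,KPV2}]\label{loc}
Each $u_0\in\mathcal S(\R^2)$ has a unique maximal solution $u\in C^\infty([0,T^*);\mathcal S)$. There is $j_0=j_0(P)$ such that $\|u(t)\|_{\Sigma^{j_0}}$ is unbounded if $T^*<\infty$. For each $j$ there is $j'$ such that, if $\|u_0\|_{\Sigma^{j'}}$ is small, then $T^*>2$ and $\|u(t)\|_{\Sigma^j}\les\|u_0\|_{\Sigma^{j'}}$ on $[0,2]$.
\end{theorem}

Our goal is to estimate $T^*$ for small data. In three dimensions, quadratic terms with a derivative allow global small solutions; see \cite{HMN} and the account in \cite{GMS}. The plane is critical, because free waves decay like $1/t$. Here global existence was proved by Cohn \cite{Co}, Delort \cite{De} and Germain, Masmoudi and Shatah \cite{GMS} for quadratic terms in which $u$ does not meet $\bar u$. Mixed terms such as $\bar u\,\partial_1u$ have a two-dimensional space-time resonant set, and they are singled out in \cite{GMS} as beyond the method. Some mixed terms with additional derivative structure are treated in \cite{Zh}.

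The bound $T^*\ge\exp(c/\e)$ is known for two neighbouring problems: mass-resonant derivative systems \cite{IKS}, and the nonlinearities $u^2$, $\bar u^2$ \cite{Liu}. Small data blow-up is known for $|u|^2$, which has no derivative \cite{IW}, and for a system on the line \cite{OS}. To our knowledge it was not known whether (H) implies global existence, or even almost global existence. We answer both questions.

We write the quadratic terms of $P$ with exactly one derivative as
\begin{equation}\label{Q}
Q=u\,\va\cdot\nabla u+\bar u\,\vb\cdot\nabla\bar u+\bar u\,\vc\cdot\nabla u+u\,\vd\cdot\nabla\bar u,\qquad \va,\vb,\vc,\vd\in\C^2,
\end{equation}
where the dot product is bilinear. The first result is that global existence fails.

\begin{theorem}\label{blow}
Let $P=Q+P_3$. Assume that $\va+2\bar\vc=\bar\vd$, that $\re(\vc-\vd)$ and $\im(\vc-\vd)$ are linearly independent, and that $P_3$ is a cubic form in $u,\bar u$ with $\im(\bar uP_3)>0$ for $u\neq0$.

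a) The only smooth solution on $[0,\infty)\times\R^2$ with $u_0\in L^2$ is $u=0$. In particular $T^*<\infty$ for every nonzero $u_0\in\mathcal S$.

b) If $u_0=\e f$ with $0\ne f\in\mathcal S$ and $0<\e\le1$, then $T^*\le\exp(C_f\e^{-6})$.
\end{theorem}

The simplest example is
\begin{equation}\label{ex}
iu_t+\Delta u=(\partial_1\re u+\partial_2\im u)\,u+i|u|^2u .
\end{equation}
Its quadratic term is a real potential, so it conserves the mass. Its cubic term is short range, and with that term alone small solutions would be global and scatter.

The second result holds for all equations. Let
$$S=2t\partial_t+x\cdot\nabla,\qquad \Omega=x_1\partial_2-x_2\partial_1,$$
let $\Gamma^\alpha$ be any product of $|\alpha|$ of the fields $\partial_1,\partial_2,S,\Omega$, and define
$$\|u(t)\|_{\mathcal N}=\sum_{|\alpha|\le3}\sup_x\Big((t+|x|^2)^{\frac12}|\Gamma^\alpha u|+t|\nabla\Gamma^\alpha u|\Big).$$

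\begin{theorem}\label{ag}
Assume (H). There are $j$ and $c_0,\e_0>0$ such that, if $u_0\in\mathcal S$ and $\|u_0\|_{\Sigma^j}\le\e\le\e_0$, then $T^*>\exp(c_0\e^{-2})$ and
\begin{equation}\label{small}
\|u(t)\|_{L^2}+\|u(t)\|_{\mathcal N}\les\e\qquad\text{for }1\le t\le\exp(c_0\e^{-2}).
\end{equation}
\end{theorem}

The decay rate $\e/t$ by itself suggests only $\exp(c/\e)$. Our third result shows that the range in \eqref{small} is the right one. Let $\sum h_{jk}\partial_ju\,\partial_k\bar u$ be the mixed quadratic terms of $P$ with two derivatives. With the unitary Fourier transform, put
$$q(\xi)=\re\Big[\big((\va+\bar\vc)\cdot\xi\big)\Big((\vc-\vd)\cdot\xi-i\sum h_{jk}\xi_j\xi_k\Big)\Big],\qquad
\mathfrak m(f)=\sup_{\xi\neq0}\int_1^\infty q(s\xi)|\hat f(s\xi)|^2\frac{ds}s .$$

\begin{theorem}\label{opt}
Assume (H). Let $f\in\mathcal S$ satisfy $\mathfrak m(f)>0$ and let $\tau>4/\mathfrak m(f)$. There is $c_1>0$ such that, for $u_0=\e f$ with $\e$ small and $T=\exp(\tau\e^{-2})$, either $T^*\le T$ or
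$$\sup_{1\le t\le T}\|u(t)\|_{\mathcal N}\ge\exp(c_1\e^{-2}).$$
\end{theorem}

Such $f$ exist as soon as $q$ is positive somewhere. This is the case whenever the cubic part of $q$ is not zero, which is an open and dense condition on $P$. For $P=\bar u\,\partial_1u$ we have $q=\xi_1^2$, and the theorem applies to every $f\ne0$.

The three results have a common source. For $|x|\ge\sqrt t$ a solution has the form
$$u=|x|^{-1}\big(M+e^{i|x|^2/4t}A\big).$$
Through the mixed terms, the outgoing wave $A\approx\e$ leaves behind a non-oscillating wake $M\approx\e^2$. The integrals of this wake along rays have size $\e^2\log t$. Thus Mizohata's condition deteriorates logarithmically, and the wake starts to amplify the wave when $\log t\approx\e^{-2}$. In Theorem \ref{blow} the wake records the flux of mass exactly. The local mass law then becomes an identity with a positive source, critical in the sense of Fujita.

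The results are Schr\"odinger analogues of those of John \cite{Jo}, John and Klainerman \cite{JK} and H\"ormander \cite{Ho} for waves in three dimensions. From these works we borrow the vector field method and the idea of an asymptotic Riccati equation. The dilation field was used for quadratic Schr\"odinger equations in \cite{GH}, and normal forms go back to \cite{Sh}. The test function method in Section \ref{sblow} is that of \cite{MP,IW}, with a lifespan argument in the spirit of \cite{IS}. What is new in that section is the identity \eqref{key} to which the method is applied.

We end with two open problems. The equations in Theorem \ref{blow} contain a cubic term, and we do not prove that a purely quadratic equation forms singularities from small data; for these we only have the alternative in Theorem \ref{opt}. Also, the lifespan for \eqref{ex} lies between $\exp(c\e^{-2})$ and $\exp(C\e^{-6})$, and we do not determine its order.

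\section{Definition of the norms}

We write $F\les G$ if $F\le CG$, and $F\approx G$ if also $G\les F$. Functions may be vector valued. The norm of $L^2(\R^2)$ is $\|\cdot\|$, and $\langle f,g\rangle=\re\int f\cdot\bar g\,dx$. We set
$$L=i\partial_t+\Delta,\quad r=|x|,\quad\theta=\frac xr,\quad R=(t+r^2)^{\frac12},\quad\rho=\frac R{\sqrt t},\quad\phi=\frac{r^2}{4t}.$$
In the exterior region $\E=\{t\ge1,\ r\ge\sqrt t\}$ we have $r\approx R$ and $\phi\approx\rho^2$.

The fields $\partial_j$ and $\Omega$ commute with $L$, and $LS=(S+2)L$. We denote by $Z^\alpha$ a product of the fields $S,\Omega$ only. Let $w^{(n)}$ be the vector of all $\Gamma^\alpha w$ with $|\alpha|\le n$, and define the pointwise size
$$N_n[w]=R|w^{(n)}|+t|\nabla w^{(n)}|.$$
To a point $(t,x)$ we attach a cell and an averaged norm:
$$D=D(t,x)=\{(t',x'):\ t/8\le t'\le t,\ R/8\le R(t',x')\le8R\},\qquad\|w\|_D^2=\frac1t\iint_D|w|^2.$$

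The amplitudes of the wave and of the wake are defined by
$$A[w]=4i\,t^2r^{-1}e^{-i\phi}\partial_tw,\qquad M[w]=rw-e^{i\phi}A[w].$$
Since $2t\partial_t=S-r\partial_r$, we have
\begin{equation}\label{dec}
rw=M+e^{i\phi}A,\qquad t\nabla w=\frac i2\theta e^{i\phi}A+\frac tr\big(\theta Sw+\theta^\perp\Omega w\big).
\end{equation}
Hence in $\E$
\begin{equation}\label{MA}
|M|+|A|\les N_1[w],\qquad |A|\les\frac tRN_1[w],\qquad N_0[w]\les|M|+|A|+\rho^{-2}N_1[w].
\end{equation}
Both amplitudes commute with $\Omega$, while $SA[w]=A[Sw+w]$ and $SM[w]=M[Sw+w]$. They will be transported by the fields
$$X_0=t\partial_t,\qquad X_1=t\partial_t+r\partial_r,$$
which satisfy $X_0+X_1=S$, $X_0\phi=-\phi$ and $X_1\phi=\phi$. We abbreviate $|XF|=|X_0F|+|X_1F|$. The integral curves $s\mapsto(st,sx)$ of $X_1$ are called rays.

Finally, first order terms are written $\beta\cdot\nabla w=\beta_1\partial_1w+\beta_2\partial_2w$, where the $\beta_j(t,x)$ are real-linear maps. On a given time interval we measure them by the Mizohata type norm
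$$[\beta]=\|\beta\|_{L^1_{x_1}L^\infty_{t,x_2}}+\|\beta\|_{L^1_{x_2}L^\infty_{t,x_1}}+\|\nabla\beta\|_{L^1_tL^\infty_x}.$$

\section{Proof of Theorem \ref{blow}}\label{sblow}

Let $p=\im(\bar u\nabla u)$. From $\bar u\nabla u=\frac12\nabla|u|^2+ip$ we get
$$Q=\dv W_2+i(\vc-\vd)\cdot p,\qquad W_2=\tfrac12\big(\va u^2+\vb\bar u^2+(\vc+\vd)|u|^2\big).$$
By hypothesis the real-linear map $\xi\mapsto(\vc-\vd)\cdot\xi$ from $\R^2$ to $\C$ has an inverse $\mathcal J$. So the equation can be solved for $p$:
\begin{equation}\label{p}
p=\mathcal J\big(\partial_tu-i\Delta u+i\dv W_2+iP_3\big).
\end{equation}
Next, $\bar u^2\nabla u=\nabla(\bar u^2u)-2|u|^2\nabla\bar u$ gives
$$\im(\bar uQ)=\dv W_3+\im\big((\va+2\bar\vc-\bar\vd)\cdot|u|^2\nabla u\big),\qquad W_3=\im\big(\tfrac13\vb\bar u^3+\vc\bar u^2u\big),$$
and the last term vanishes by hypothesis. We insert \eqref{p} in the mass law $\partial_t|u|^2+2\dv p=2\im(\bar uP)$ and obtain
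\begin{equation}\label{key}
\partial_t\big(|u|^2+2\dv\mathcal Ju\big)=2\im(\bar uP_3)+2\dv\Big(W_3+\mathcal J\big(i\Delta u-i\dv W_2-iP_3\big)\Big).
\end{equation}
Here $\im(\bar uP_3)\approx|u|^4$, and every derivative can be moved to a test function.

Let $B_j=\{t\ge0,\ t+|x|^2\le4^j\}$ and assume that $u$ is smooth on $B_{j+1}$. Take $\psi=\chi(4^{-j}(t+|x|^2))^4$, where $0\le\chi\le1$ is smooth, equal to $1$ on $[0,1]$ and to $0$ on $[4,\infty)$. Define
$$y_j=\iint_{B_j}|u|^4,\qquad z_j=\iint_{B_{j+1}\setminus B_j}\psi|u|^4\le y_{j+1}-y_j,\qquad\eta_j=\|u_0\|_{L^2(|x|\ge2^j)}.$$
We multiply \eqref{key} by $\psi$ and integrate by parts over $t\ge0$. The terms at $t=0$ are $\int\psi|u_0|^2dx$, which has the same sign as the source, and $-2\int\nabla\psi\cdot\mathcal Ju_0\,dx=O(\eta_j)$. Each remaining term has degree $l\in\{1,2,3\}$ in $u$ and carries $4-l$ derivatives of $\psi$, if $\partial_t$ is counted twice. Since $|B_{j+1}|\approx2^{4j}$, H\"older's inequality bounds it by
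$$C2^{-(4-l)j}\iint_{B_{j+1}\setminus B_j}\psi^{\frac l4}|u|^l\les z_j^{\frac l4}.$$
Therefore
\begin{equation}\label{test}
\int_{|x|\le2^j}|u_0|^2+y_j+z_j\les\eta_j+z_j^{\frac14}+z_j^{\frac34}.
\end{equation}
In particular $y_j+z_j\le C$, where $C$ depends only on $P$ and on an upper bound for $\|u_0\|$. With constants of this kind, \eqref{test} becomes
\begin{equation}\label{test2}
\int_{|x|\le2^j}|u_0|^2+y_j\les\eta_j+(y_{j+1}-y_j)^{\frac14}.
\end{equation}

If $u$ is global, then $y_j$ is increasing and bounded, so the right side of \eqref{test2} tends to zero. Hence $u=0$, which is a).

For b) we allow constants to depend on $f$. We have $\eta_j\les\e2^{-j}$. So for $j\ge C_f+\log_2(1/\e)$ the term $\eta_j$ is absorbed by the first term of \eqref{test2}, which is $\approx\e^2$. The bounded sequence $Y_j=\e^2+y_j$ then satisfies $Y_{j+1}\ge Y_j+cY_j^4$ as long as $4^{j+1}<T^*$. It follows that
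$$Y_j^{-3}-Y_{j+1}^{-3}\ge Y_j^{-3}\big(1-(1+cY_j^3)^{-3}\big)\gtrsim1.$$
Since $0<Y_j^{-3}\le\e^{-6}$, this can hold for at most $C\e^{-6}$ values of $j$. This proves b). \qed

\begin{remark}
For $P=Q$, with the same conditions on $Q$, we still get \eqref{test} without $y_j+z_j$ on the left. Thus, unlike free waves, no solution with $0\ne u_0\in L^2$ belongs to $L^4([0,\infty)\times\R^2)$.
\end{remark}

\section{Linear estimates}

In this section $w$ is smooth in $t$ with values in $\mathcal S$, and $M=M[w]$, $A=A[w]$.

\subsection{Basic estimates}

Since $(r\partial_r)^2=S^2-4X_1X_0$, we have
$$r^2L=4(i\phi-X_1)X_0+S^2+\Omega^2.$$
Differentiating $A=4i(t/r)e^{-i\phi}X_0w$ and $M=rw-e^{i\phi}A$ now gives the exact system
\begin{equation}\label{sys}
X_1A=-ie^{-i\phi}G,\qquad X_0M=-e^{i\phi}X_0A=-iG-e^{i\phi}SA,
\end{equation}
where $G=trLw-\frac tr(S^2+\Omega^2)w$. Using $X_0+X_1=S$ and \eqref{MA}, we deduce that in $\E$
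\begin{equation}\label{XMA}
|XM|+|XA|\les N_2[w]+tR|Lw|.
\end{equation}

\begin{lemma}\label{nf}
Suppose that $trLw=\sum_{|j|\le2}e^{ij\phi}F_j+H$ in $\E$, and let
$$\mathfrak e=|H|+\rho^{-2}\Big(N_3[w]+tR\sum_{|\alpha|\le1}|Z^\alpha Lw|+\sum_j\big(|F_j|+|XF_j|\big)\Big).$$
Then there are functions $\tilde M=M+O(\mathfrak e)$ and $\tilde A=A+O(\mathfrak e)$ such that
\begin{equation}\label{tr}
X_0\tilde M=-iF_0+O(\mathfrak e),\qquad X_1\tilde A=-iF_1+O(\mathfrak e).
\end{equation}
\end{lemma}

\begin{proof}
Up to $O(\mathfrak e)$, the other terms in \eqref{sys} have the form $e^{ij\phi}F$ with $j\ne0$, where $F$ is a multiple of some $F_l$ or of $SA$. We have $\phi^{-1}(|F|+|XF|)\les\mathfrak e$; for $SA$ this follows from \eqref{MA} and \eqref{XMA} applied to $Sw+w$. These terms are removed by the identity
$$e^{ij\phi}F=X_1\Big(\frac{e^{ij\phi}F}{ij\phi}\Big)+O\big(\phi^{-1}(|F|+|XF|)\big),$$
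which also holds with $-X_0$ in place of $X_1$.
\end{proof}

\begin{lemma}\label{ell}
Fix $t>0$ and let $0\le\zeta(x)\le1$ satisfy $|\nabla\zeta|\les1/R$. Then
$$\Big\|\zeta\frac tR\nabla w\Big\|\les\|w\|+\|\zeta\rho^{-2}Sw\|+\|\zeta\rho^{-2}tLw\|.$$
\end{lemma}

\begin{proof}
We use the elliptic equation
\begin{equation}\label{elleq}
2it\Delta w+x\cdot\nabla w=Sw+2itLw.
\end{equation}
Multiplying by $\zeta^2tR^{-2}\bar w$, integrating by parts and using $t\le R^2$, we get
$$\int\zeta^2\frac{t^2}{R^2}|\nabla w|^2\les\int\zeta|w|\Big(\frac tR|\nabla w|+\rho^{-2}|Sw|+\rho^{-2}t|Lw|\Big).$$
The Cauchy--Schwarz inequality concludes the proof.
\end{proof}

The next lemma is a local inequality of Klainerman--Sobolev type.

\begin{lemma}\label{ks}
At a point $(t,x)$ with $t\ge1$, and with $D=D(t,x)$, we have
$$N_0[w]\les\sum_{|\alpha|\le6}\big(\|Z^\alpha w\|_D+t\|Z^\alpha Lw\|_D\big)+\mathbf 1_{r<\sqrt t}\ t^{\frac32}\sup_D|Lw|.$$
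\end{lemma}

\begin{proof}
Let $K_n$ be the sum above, taken over $|\alpha|\le n$.

{\bf Case 1: $r\ge\sqrt t$.} In the coordinates $(\log\phi,\log r,\arg x)$ the coordinate fields are $-X_0,S,\Omega$. The box $\Pi=\{\phi\le\phi'\le2\phi,\ r/2\le r'\le r\}$ has fixed size in these coordinates and is contained in $D$. The coordinate measure is $\frac{dt}t\frac{dx}{r^2}$, so $\|rF\|_{L^2(\Pi)}\les\|F\|_D$.

Let $W=rw$. Then $e^{i\phi}A=i\phi^{-1}X_0W$. By \eqref{sys}, the function
$$M'=M+i\phi^{-1}SW=W-i\phi^{-1}X_0W+i\phi^{-1}SW$$
satisfies $X_0M'=-iG+i\phi^{-1}SW$. Hence $\|X_0M'\|_{L^2(\Pi)}\les K_2$. The mean of $M'$ against a bump function of $\log\phi$ is $O(K_1)$ in $L^2$ of the other two variables, as we see by integrating $X_0W$ by parts. Poincar\'e's inequality gives $\|M'\|_{L^2(\Pi)}\les K_2$, and the same bound follows for $M$ and $A$.

We apply this to $Z^\alpha w$ with $|\alpha|\le3$ and use \eqref{sys} again. This bounds $Z^\alpha(M,A)$ and $X_0Z^\alpha(M,A)$ in $L^2(\Pi)$ by $K_5$ for $|\alpha|\le2$. Sobolev's inequality gives $|M|+|A|\les K_5$. In the same way $r|Sw|+r|\Omega w|\les K_6$, and we conclude by \eqref{dec}.

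{\bf Case 2: $r<\sqrt t$.} By scaling we may take $t=1$. Sobolev's inequality along the orbits of $S$ bounds $w$, $Sw$, $S^2w$ and $LSw$ at time $1$ in $L^2(|x|\le3)$ by $K_3$. Interior regularity for \eqref{elleq}, applied to $Sw$, bounds $Sw$ in $H^2(|x|\le2)\subset L^\infty$. So the right side of \eqref{elleq} is bounded on $|x|\le2$, and interior regularity bounds $w$ in $C^1(|x|\le1)$.
\end{proof}

\subsection{Smoothing estimates}

The first estimate allows a source which has the same size on all dyadic shells.

\begin{lemma}\label{ky}
Assume $\|\langle x\rangle w(1)\|\le\e$ and $\|\mathbf 1_{\lambda\le R\le2\lambda}Lw\|_{L^1([1,T];L^2)}\le\eta$ for all $\lambda\ge1$. Then for $8\le t\le T$
$$\|w\|_{D(t,x)}\les\rho^{\frac34}\big(\eta+\e t^{-\frac18}\big).$$
\end{lemma}

\begin{proof}
We use the Kato--Yajima estimate \cite{KY,Vi} in the plane:
$$\big\||x|^{-\frac34}e^{is\Delta}g\big\|_{L^2_{s,x}}\les\big\||\nabla|^{-\frac14}g\big\|.$$
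By the dual Hardy inequality the right side is $\les\||x|^{1/4}g\|$. We also have $|e^{is\Delta}g(x)|=|2s|^{-1}|(e^{-i\Delta/4s}\hat g)(x/2s)|$. After a change of variables, the same estimate for $\hat g$ gives
$$\big\||s|^{-\frac14}|x|^{-\frac34}e^{is\Delta}g\big\|_{L^2_{s,x}}\les\big\||x|^{-\frac14}g\big\|.$$
With $R$ and $\rho$ evaluated at $(t,x)$, these two bounds imply, for either sign,
$$\Big(\frac1t\int_0^t\int_{|y|\le8R}|e^{is\Delta}g|^2dy\,ds\Big)^{\frac12}\les\rho^{\frac34}\big\|(|y|/\sqrt t)^{\pm\frac14}g\big\|.$$
In Duhamel's formula we split $Lw$ into dyadic shells. We take the plus sign for $w(1)$ and for the shells with $\lambda\le4\sqrt t$. On the other shells $|y|\approx\lambda$ up to time $t$, and we take the minus sign. Minkowski's inequality leaves two geometric series.
\end{proof}

The second estimate recovers the derivative in the nonlinearity.

\begin{lemma}\label{ls}
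Let $Lw=\beta\cdot\nabla w+F$ on a compact interval $I$, with $[\beta]$ sufficiently small. Then, uniformly in $I$,
$$\Big|\int_I\langle i\beta\cdot\nabla w,w\rangle dt\Big|\les[\beta]\big(\|w\|_{L^\infty L^2}+\|F\|_{L^1L^2}\big)^2.$$
\end{lemma}

\begin{proof}
Choose multipliers $\pi_\nu$, $\nu=(\lambda,j)\in2^{\mathbb Z}\times\{1,2\}$, with $\sum\pi_\nu^2=1$. Their symbols are smooth, real, even functions of $\xi/\lambda$ supported where $|\xi|\approx|\xi_j|\approx\lambda$; in particular they commute with conjugation. The commutator theorem of Calder\'on and Coifman--Meyer \cite{CM} states that $\|[\pi,\beta]\cdot\nabla g\|\les\|\nabla\beta\|_{L^\infty}\|g\|$ for Mikhlin multipliers $\pi$ of order zero. We apply it to $\sum\pm\pi_\nu$ and average over the signs:
\begin{equation}\label{com}
\sum_\nu\|[\pi_\nu,\beta]\cdot\nabla g\|^2\les\|\nabla\beta\|_{L^\infty}^2\|g\|^2.
\end{equation}
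Let $w_\nu=\pi_\nu w$ and $t_0=\min I$. Put $s_\nu=\lambda^{1/2}\|w_\nu\|_{L^\infty_{x_j}L^2}$, where $L^2$ refers to $t$ and the other space variable. We use the one-dimensional smoothing estimates of \cite{KPV1}, with Plancherel's theorem in the other variable. They give
$$s_\nu\les\|w_\nu(t_0)\|+\|F'\|_{L^1_tL^2_x}+\lambda^{-\frac12}\|F''\|_{L^1_{x_j}L^2}\qquad\text{if }Lw_\nu=F'+F''.$$
We take $F'=\pi_\nu F+[\pi_\nu,\beta]\cdot\nabla w$ and $F''=\beta\cdot\nabla w_\nu$. The last term is then $\les[\beta]s_\nu$ and can be absorbed. By \eqref{com} and Minkowski's inequality,
$$\sum_\nu s_\nu^2\les\big(\|w\|_{L^\infty L^2}+\|F\|_{L^1L^2}\big)^2.$$
Finally $\langle i\beta\cdot\nabla w,w\rangle=\sum_\nu\langle i\beta\cdot\nabla w_\nu+i[\pi_\nu,\beta]\cdot\nabla w,w_\nu\rangle$. Its integral over $I$ is $\les[\beta]\big(\sum s_\nu^2+\|w\|_{L^\infty L^2}^2\big)$.
\end{proof}

\section{Nonlinear estimates - Proof of Theorem \ref{ag}}

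For the solution $u$ we write
$$U_n=u^{(n)},\quad E_n(t)=\|U_n(t)\|,\quad N_n=N_n[u],\quad M_n=M[U_n],\quad A_n=A[U_n].$$

\subsection{Basic estimates}

Let $n\ge2$ and $n'=\lfloor n/2\rfloor+1$. By (H) and the Leibniz rule, $LU_n$ is a linear combination of terms of two kinds, in which any factor may be conjugated:
\begin{itemize}
\item products $v\,\partial_jw$, where $v,w$ are components of $U_n$ and at least one is a component of $U_{n'}$;
\item products of three or more factors, one a component of $U_n$ or $\nabla U_n$ and the others components of $U_{n'}$.
\end{itemize}
In a quadratic term with two derivatives, the factor of lower order, together with its derivative, plays the role of $v$. Suppose that $t\ge1/8$ and $N_{n'+2}\le1$. Then
\begin{equation}\label{n1}
tR|LU_n|\les N_{n'}N_n,
\end{equation}
and we can write, with real-linear $\beta$ and $V$,
\begin{equation}\label{n2}
LU_n=\beta\cdot\nabla U_n+VU_n,\qquad R|\beta|+t|\nabla\beta|+t|V|\les N_{n'}.
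\end{equation}

In $\E$ we substitute \eqref{dec} in the terms of the first kind. This gives
\begin{equation}\label{n3}
trLU_n=\sum_{|j|\le2}e^{ij\phi}F_j+H,
\end{equation}
where the $F_j$ are real-bilinear in $M_n,A_n$ with coefficients depending only on $\theta$. The remainder $H$ collects the contribution of the last term in \eqref{dec} and the terms of the second kind; for these we use $|\nabla U_n|\les N_{n+1}/R$. Only products $A\bar A$ enter $F_0$, and only products $MA$, $\bar MA$ enter $F_1$. Together with \eqref{XMA} this shows that
\begin{equation}\label{n4}
|F_0|\les|A_{n'}||A_n|,\qquad|F_1|\les|M_{n'}||A_n|+|A_{n'}||M_n|,
\end{equation}
\begin{equation}\label{n5}
\rho^2|H|+|F_j|+|XF_j|\les N_{n'+2}N_{n+2}.
\end{equation}
So Lemma \ref{nf} applies to $U_n$ with $\mathfrak e\les\rho^{-2}N_{n+3}$.

We now set up a continuity argument. Fix $k=\max(60,j_0+8)$. We only use $n\le k+10$, so that $n'+2\le k-19$. Time derivatives can be computed from the equation. Hence, by Theorem \ref{loc}, we can choose $j$ so that
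\begin{equation}\label{init}
\|\langle x\rangle U_{k+10}(t)\|+\sup_x\langle x\rangle^2N_{k+10}(t,x)\le C_0\e\qquad\text{for }0\le t\le2.
\end{equation}
Let $2\le T<T^*$ with $\e^2\log T\le c_0\le1$. From now on all times are at most $T$. Define
$$\F=\sup_x\int_{\{t\le T:\ (t,x)\in\E\}}|A_{k-10}(t,x)|^2\frac{dt}t$$
and assume that
\begin{equation}\label{boot}
E_k\le2C_0\e,\qquad N_{k-7}\le\e^{\frac12},\qquad\F\log T\le1.
\end{equation}
These inequalities are strict for $T=2$ and small $\e$, and the quantities involved are continuous in $T$. We will show that they remain strict if $c_0$ and $\e$ are small. Implicit constants may depend on $P$, $k$ and $C_0$, but not on $c_0$, $\e$ or $T$.

\subsection{Pointwise estimates}

The point of the next result is that the solution has size $\e^2$, not $\e$, in the region $|x|\ll t$.

\begin{proposition}\label{pw}
Assume \eqref{boot}. Then for $t\ge1$
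\begin{equation}\label{p1}
N_{k-7}\les\e,\qquad\|tLU_{k-1}\|\les\e^2,
\end{equation}
\begin{equation}\label{p2}
\F\les\e^2,\qquad|M_{k-10}|\les\e^2+\e\rho^{-2}\ \text{ in }\E,
\end{equation}
\begin{equation}\label{p3}
N_{k-19}\les\min\Big(\e^2+\e\Big(\frac Rt\Big)^{\frac14},\ \e\frac tR\Big).
\end{equation}
\end{proposition}

\begin{proof}
{\bf Step 1.} For $t\ge1/8$, Lemma \ref{ell} with $\zeta=1$ and \eqref{n1} give
$$\|N_{k-1}/R\|\les E_k+\|tLU_{k-1}\|\les\e+\e^{\frac12}\|N_{k-1}/R\|.$$
Hence $\|N_{k-1}/R\|+\|tLU_{k-1}\|\les\e$. We apply Lemma \ref{ks} to $U_{k-7}$. Its last term is $O(\e)$ by \eqref{n1} and \eqref{boot}, so $N_{k-7}\les\e$. Using \eqref{n1} once more we get \eqref{p1}. By \eqref{init}, it also holds for $t\le1$.

The last term of Lemma \ref{ks} is absent in $\E$, and cells with different dyadic values of $R$ have bounded overlap. Therefore
\begin{equation}\label{env}
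\int_0^\infty\omega(\lambda)^2\frac{d\lambda}\lambda\les\e^2,\qquad\omega(\lambda):=\sup\{|A_{k-10}(T,y)|:\ (T,y)\in\E,\ \lambda/2\le|y|\le2\lambda\}.
\end{equation}

{\bf Step 2.} We use \eqref{tr} for $n=k-10$, with $\mathfrak e\les\e\rho^{-2}$. Integrating the first equation from time $1$ at fixed $x$, and using \eqref{init} and \eqref{n4}, we get in $\E$
\begin{equation}\label{Mint}
|M_n(t,x)|\les\int_1^t|A_n(s,x)|^2\frac{ds}s+\e\rho^{-2}\le\F+\e\rho^{-2}.
\end{equation}
A ray stays in $\E$ once it has entered, and $\phi$ grows linearly along it. So on the part of any ray lying in $\E$ we have
\begin{equation}\label{ray}
\int|M_n|\frac{dt}t\les\F\log T+\e\les1.
\end{equation}
Since $|X_1\tilde A_n|\les|M_n||\tilde A_n|+\mathfrak e$, Gronwall's inequality backwards from time $T$ gives
$$|A_n(t,x)|\les\omega(T\lambda/t)+\e\rho^{-2}\qquad\text{if }(t,x)\in\E,\ \lambda\le R\le2\lambda.$$
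Now \eqref{env} and \eqref{Mint} imply \eqref{p2}. By \eqref{MA}, and by \eqref{p1} outside $\E$, it follows that
$$N_n\les\omega(T\lambda/t)+\e^2+\e t\lambda^{-2}\qquad\text{for }\lambda\le R\le2\lambda.$$
On this shell $t\le4\lambda^2$. So \eqref{n1} gives
\begin{equation}\label{shell}
\|\mathbf 1_{\lambda\le R\le2\lambda}LU_{k-10}\|_{L^1([1,T];L^2)}\les\int_1^T\sup_{\lambda\le R\le2\lambda}N_n^2\ \frac{dt}t\les\e^2+\e^4\log T\les\e^2.
\end{equation}

{\bf Step 3.} By \eqref{shell} and Lemma \ref{ky}, $\|U_{k-10}\|_D\les\rho^{3/4}(\e^2+\e t^{-1/8})$. For $1\le t\le8$ this bound follows from \eqref{boot} instead. Lemma \ref{ks}, \eqref{n1} and \eqref{p1} now give
\begin{equation}\label{p4}
N_{k-16}\les\rho^{\frac34}\big(\e^2+\e t^{-\frac18}\big).
\end{equation}

{\bf Step 4.} To remove the factor $\rho^{3/4}$ we use \eqref{tr} again, now for $n=k-19$. Since $\rho^{-1/4}t^{-1/8}=R^{-1/4}$, \eqref{p4} gives
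$$\mathfrak e\les\rho^{-2}N_{k-16}\les\rho^{-1}\big(\e^2+\e R^{-\frac14}\big).$$
Integrating at fixed $x$ and using $\F\les\e^2$, we get $|M_n|\les\e^2+\e R^{-1/4}$ in $\E$.

Consider a ray with speed $v=r/t\le1$. It enters $\E$ at time $v^{-2}$, where $|\tilde A_n|\les\e^2+\e v^{1/4}$ by \eqref{p4}. From then on $R\ge1/v$. By \eqref{ray} and Gronwall's inequality, $|A_n|\les\e^2+\e v^{1/4}$ on this ray. As $R^{-1}\le R/t$, \eqref{MA} gives the first bound in \eqref{p3} for $\sqrt t\le r\le t$. For $r\le\sqrt t$ it follows from \eqref{p4}, and for $r\ge t$ from \eqref{p1}.

The second bound follows from \eqref{p1} if $r\le t$. If $r\ge t$, then $|A_{k-10}|\les\e t/R$ by \eqref{MA}, and $|M_{k-10}|\les\e t/R$ by \eqref{Mint}. We conclude by \eqref{MA}.
\end{proof}

The last two inequalities in \eqref{boot} are thus strict. It remains to treat $E_k$.

\subsection{Energy estimates}

We begin with a crude bound at higher order.

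\begin{proposition}\label{crude}
Assume \eqref{boot} and let $\delta=1/100$. Then for $t\ge1$
$$E_{k+10}+\|tLU_{k+9}\|\les\e t^\delta,\qquad N_{k+3}\les\e t^\delta\ \text{ in }\E.$$
\end{proposition}

\begin{proof}
We use \eqref{n2} with $n=k+10$ on an interval $[t_0,t_1]\subset[t_0,2t_0]$, $t_0\ge1$. After division by $R$, both bounds in \eqref{p3} decrease in $R$. We use the first for $|x_j|\le t_0$ and the second for $|x_j|\ge t_0$, and obtain
$$[\beta]+\|V\|_{L^1L^\infty}\les\e^2\log(2t_0)+\e\les c_0+\e.$$
Since $\frac d{dt}E_n^2=-2\langle iLU_n,U_n\rangle$, Lemma \ref{ls} gives
$$\sup_{[t_0,t_1]}E_n^2\le E_n(t_0)^2+C(c_0+\e)\sup_{[t_0,t_1]}E_n^2.$$
For small $c_0$ and $\e$, iteration over dyadic intervals gives $E_n\les\e t^\delta$. The other two bounds follow from Lemmas \ref{ell} and \ref{ks}, as in Step 1 above.
\end{proof}

At order $k$ there is no growth on our time scale.

\begin{proposition}\label{sharp}
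Assume \eqref{boot}. If $2\le t_0\le t_1\le t_0^{5/4}$, then
$$|E_k(t_1)^2-E_k(t_0)^2|\les\e^3(\log t_0)^{\frac12}.$$
\end{proposition}

\begin{proof}
We write $U,M,A$ for $U_k,M_k,A_k$, and put $I=[t_0,t_1]$, $\ell=\log t_0$. Let $\chi(x)$ be a fixed smooth function of $\ell^{-1}\log r$, with values in $[0,1]$, equal to $1$ for $r\le t_0^{3/4}$ and to $0$ for $r\ge t_0^{7/8}$. Let $\mathcal O=\{r\ge t_0^{3/4}\}$. On $I\times\mathcal O\subset\E$ we have $\rho^2\ge t_0^{1/4}$ and
\begin{equation}\label{chi}
|\nabla\chi|\les(\ell R)^{-1},\qquad|\Delta\chi|\les(\ell R^2)^{-1}.
\end{equation}
We apply Lemma \ref{ell} with $\zeta=1$ on $\mathcal O$ and $\zeta=0$ for $r\le\frac12t_0^{3/4}$. By Proposition \ref{crude} and \eqref{dec}, for $t\in I$,
\begin{equation}\label{top}
\Big\|\frac tR\nabla U\Big\|_{L^2(\mathcal O)}+\|M\|_*+\|A\|_*\les\e+\e t_0^{-\frac14}t^\delta\les\e,
\end{equation}
where $\|\cdot\|_*$ is the norm of $L^2(\mathcal O;r^{-2}dx)$. We split $\int_I\langle iLU,U\rangle dt$ according to $1=\chi^2+(1-\chi^2)$.

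{\bf The inner part.} For $r\le2t_0^{7/8}$, \eqref{p3} gives $N_{k'}\les\kappa:=\e^2+\e t_0^{-1/32}$. Let $\tilde\beta$ be the coefficient $\beta$ of \eqref{n2}, cut off smoothly between $r=t_0^{7/8}$ and $r=2t_0^{7/8}$. Then $[\tilde\beta]\les\kappa\ell\les c_0+\e$. The function $w=\chi U$ solves
$$Lw=\tilde\beta\cdot\nabla w+F'+F'',\qquad F'=\chi VU-(\beta\cdot\nabla\chi)U,\quad F''=2\nabla\chi\cdot\nabla U+(\Delta\chi)U.$$
By \eqref{n2} we have $\|F'(t)\|\les\kappa\e/t$. By \eqref{chi} and \eqref{top} we have $\|F''(t)\|\les\e/(\ell t)$. So both are $O(\e)$ in $L^1(I;L^2)$. Since $\chi LU=\tilde\beta\cdot\nabla w+F'$, Lemma \ref{ls} gives
$$\Big|\int_I\langle i\chi^2LU,U\rangle dt\Big|\les\kappa\ell\e^2.$$

{\bf The outer part.} By \eqref{dec} and \eqref{n3},
$$\int(1-\chi^2)\,\bar U\cdot LU\,dx=\frac1t\int(1-\chi^2)\big(\bar M+e^{-i\phi}\bar A\big)\cdot\Big(\sum_je^{ij\phi}F_j+H\Big)\frac{dr}r\,d\theta.$$
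In the oscillating terms we integrate by parts once in $\log r$, using $r\partial_r\phi=2\phi$. By \eqref{XMA}, \eqref{n5} and Proposition \ref{crude}, these terms and those containing $H$ contribute at most
$$\frac Ct\int_{\mathcal O}\rho^{-2}\e N_{k+2}^2\frac{dr}r\,d\theta\les\frac{\e^3t_0^{-1/8}}t\le\frac{\kappa\e^2}t.$$
By \eqref{n4} the remaining integrand satisfies
$$|\bar M\cdot F_0+\bar A\cdot F_1|\les|M_{k'}||A|^2+|A_{k'}||A||M|.$$
By \eqref{p2} we have $|M_{k'}|\les\kappa$ on $I\times\mathcal O$. So the first term also contributes $O(\kappa\e^2/t)$.

For the second term let $J(x)=\int_I|A_{k'}||A|\frac{dt}t$. By the Cauchy--Schwarz inequality, \eqref{p2} and \eqref{top},
$$\|J\|_*\le\F^{\frac12}\Big(\int_I\|A\|_*^2\frac{dt}t\Big)^{\frac12}\les\e^2\ell^{\frac12}.$$
We integrate the first equation in \eqref{tr}, where now $\mathfrak e\les\e t^{1+\delta}r^{-2}$. This gives
$$\sup_{t\in I}|M|\les|M(t_0)|+J+\e t_1^{1+\delta}r^{-2}\quad\text{on }\mathcal O,\qquad\text{so}\qquad\big\|\sup_{t\in I}|M|\big\|_*\les\e.$$
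The integral over $I$ of the second term is therefore $\les\|J\|_*\|\sup_I|M|\|_*\les\e^3\ell^{1/2}$.

Since $\e^2\ell\le1$, we have $\kappa\ell\les\e\ell^{1/2}$, and the proposition follows.
\end{proof}

\subsection{End of the proof}

We apply Proposition \ref{sharp} with $t_0=2^{(5/4)^l}$, $l=0,1,\dots$, and sum a geometric series:
$$E_k(t)^2\le C_0^2\e^2+C\e^3(\log T)^{\frac12}\le\big(C_0^2+Cc_0^{\frac12}\big)\e^2.$$
For small $c_0$ the first inequality in \eqref{boot} is strict as well. Hence \eqref{boot} and \eqref{p1} hold for all $T<T^*$ with $\e^2\log T\le c_0$.

Suppose that $T^*\le\exp(c_0\e^{-2})$. On $[0,T^*)$ the norm $\|u\|_{H^{j_0}}$ is bounded, and $|\partial^\gamma u|\les\langle x\rangle^{-1}$ for $|\gamma|\le j_0+1$. Since $P$ is at least quadratic, for $l\ge1$ and $l+|\alpha|\le j_0$ we get
$$\frac d{dt}\|\langle x\rangle^l\partial^\alpha u\|\les\sum_{|\gamma|\le|\alpha|+1}\|\langle x\rangle^{l-1}\partial^\gamma u\|.$$
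By induction on $l$, $\|u\|_{\Sigma^{j_0}}$ is bounded on $[0,T^*)$. This contradicts Theorem \ref{loc}. So $T^*>\exp(c_0\e^{-2})$, and \eqref{small} follows from \eqref{boot} and \eqref{p1}. \qed

\section{The Riccati equation - Proof of Theorem \ref{opt}}

Choose $v_0>0$ and a unit vector $\theta$ such that
$$m_0:=\int_{v_0}^\infty q(v\theta/2)\,|\hat f(v\theta/2)|^2\frac{dv}v>\frac4\tau.$$
Assume, for contradiction, that $T^*>T$ and $\|u(t)\|_{\mathcal N}\le\exp(c_1\e^{-2})$ on $[1,T]$. We work at the points $(t,r\theta)$ with
$$r_0:=\e^{-10}\le r\le v_0T,\qquad1\le t\le r/v_0,$$
which lie in $\E$ for small $\e$. We put $v=r/t\in[v_0,r]$ and $\xi=v\theta/2$. Constants may now depend on $f$ and $v_0$. By Theorem \ref{ag} there is $c_2>0$, independent of $c_1$, such that $N_3\les\Lambda$ at these points, where
$$\Lambda=1\ \text{ if }r\le\exp(c_2\e^{-2}),\qquad\Lambda=\exp(c_1\e^{-2})\ \text{ otherwise.}$$

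Let $M=M[u]$ and $A=A[u]$. We substitute \eqref{dec} in $trP$, this time in both gradients of the terms with two derivatives. We obtain the expansion required in Lemma \ref{nf}, with
$$F_0=\Big(\frac i2(\vc-\vd)\cdot\theta+\frac v4\sum h_{jk}\theta_j\theta_k\Big)|A|^2,\qquad F_1=\frac i2\big((\va\cdot\theta)M+(\vc\cdot\theta)\bar M\big)A,$$
and $\rho^2|H|+|F_j|+|XF_j|\les v\Lambda^C$. Here $C$ depends only on the degree of $P$. Since $v\rho^{-2}\le1/r$, we have $\mathfrak e\les\Lambda^C/r$. By \eqref{MA} we also have $v|A|+v|\tilde A|\les\Lambda^C$. Define
$$\mu=\re\big(((\va+\bar\vc)\cdot\theta)\,\tilde M\big),\qquad g=\frac{q(\xi)}{2|\xi|^2}|\tilde A|^2.$$
Both are $O(\Lambda^C)$, and both are $O(\Lambda^C/r)$ at $t=1$. Since $X_1\xi=0$, \eqref{tr} gives
\begin{equation}\label{kin}
X_0\mu=g+O(\Lambda^C/r),\qquad X_1g=\mu g+O(\Lambda^C/r).
\end{equation}
We consider
$$m(r)=\int_1^{r/v_0}g(t,r\theta)\frac{dt}t=\int_{v_0}^rg(r/v,r\theta)\frac{dv}v.$$
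The second formula gives $rm'(r)=g(1,r\theta)+\int_1^{r/v_0}X_1g\,\frac{dt}t$. By \eqref{kin},
$$\mu(t,r\theta)=\int_1^tg(s,r\theta)\frac{ds}s+O(\Lambda^Cr^{-1}\log r).$$
Inserting this in the second equation of \eqref{kin}, we arrive at
\begin{equation}\label{ric}
rm'(r)=\frac12m(r)^2+O\big(\Lambda^Cr^{-\frac12}\big).
\end{equation}
If $c_1$ is small compared with $c_2$, the integral of the error over $r\ge r_0$ against $dr/r$ is $O(\e^5)$.

It remains to compute $m(r_0)$. Let $u^0=e^{it\Delta}f$ and $w=u-\e u^0$. For $t\le r_0/v_0$, \eqref{init} and \eqref{p1} give $\|Lw^{(7)}\|\les\e^2/(1+t)$. Since $w^{(7)}(0)=0$, we get $\|w^{(7)}\|\les\e^2|\log\e|$. By Lemma \ref{ks} and \eqref{MA}, $|A[w]|\les\e^2|\log\e|$ at $r=r_0$. Moreover $v|A|\les\e$ there. For the free wave we have $|A[u^0]|=4t^2r^{-1}|e^{it\Delta}\Delta f|$. By the explicit formula for $e^{it\Delta}$, this is $O(v^{-2})$ uniformly for $t\ge1$ and $v\ge v_0$, and it tends to $|\xi||\hat f(\xi)|$ as $t\to\infty$ with $\xi$ fixed.

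Replacing $\tilde A$ first by $A$ and then by $\e A[u^0]$ therefore changes $m(r_0)$ by $O(\e^3|\log\e|^2)$. Dominated convergence gives $m(r_0)=(\frac12m_0+o(1))\e^2$. By \eqref{ric},
$$m(r)\ge y(r):=\Big(\frac{m_0}2-o(1)\Big)\e^2+\frac12\int_{r_0}^rm(s)^2\frac{ds}s,$$
where $o(1)$ does not depend on $r$. Thus $ry'\ge\frac12y^2$, and so $\log(r/r_0)\le2/y(r_0)$. At $r=v_0T$ this reads $\tau\le4/m_0+o(1)$, which is false for small $\e$. \qed

\end{document}
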